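\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\fa}{\mathfrak a}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\J}{\mathcal J}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\Gamma}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\JK}{\operatorname{JK}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{The hypergeometric Plancherel formula for all locally integrable weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Plancherel formula for the Heckman--Opdam hypergeometric transform for every root system, reduced or not, and every real multiplicity function whose weight is locally integrable. The Plancherel measure is given explicitly, with all its constants. In particular we list the square integrable hypergeometric functions and compute their norms.
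\end{abstract}

\maketitle

\section{Introduction}

We begin by fixing notation and recalling what is known about the spectral problem for the hypergeometric system. The new results are described at the end of the section.

Let $\fa$ be an $n$-dimensional Euclidean space, identified with its dual. Let $R$ be an irreducible integral root system spanning $\fa$, not necessarily reduced, with Weyl group $W$, positive roots $R_+$ and positive chamber $\fa_+$. Let $\Lambda$ be the lattice spanned by the coroots. We take the inner product rational on $\Lambda$, and normalize $dx$ so that $\Lambda$ has covolume $1$. We write $\N=\{0,1,2,\dots\}$. For $k$ in the space $\K$ of real $W$-invariant functions on $R$, put $\rho(k)=\frac12\sum_{\alpha\in R_+}k_\alpha\alpha$ and
\[
L(k)=\Delta+\sum_{\alpha\in R_+}k_\alpha\coth(\alpha/2)\,\partial_\alpha,
\qquad
\delta(k;x)=\prod_{\alpha\in R_+}|2\sinh(\alpha(x)/2)|^{2k_\alpha}.
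\]
The problem is to decompose $L^2(\fa_+,\delta(k;x)dx)$ under $L(k)$ and the operators that commute with it, with $C_c^\infty(\fa)^W$ as the space of test functions. It makes sense on the set $\K_1$ of those $k$ for which $\delta(k;\cdot)$ is locally integrable.

We use the following coordinates on $\K$. For simply laced $R$, $k$ is a number. For $G_2$ and $F_4$, $l$ and $s$ are the multiplicities of the roots whose \emph{coroots} are long and short respectively. For $BC_n=\{\pm e_i,\pm2e_i,\pm e_i\pm e_j\}$, let $k_1,k_2$ be the multiplicities of $e_i,2e_i$, and put
\[
\ka=-k_{e_i\pm e_j},\qquad \{a,b\}=\{\tfrac12k_1+k_2,\ \tfrac12(k_1+1)\},\qquad a\le b .
\]
For $n=1$, $\ka$ is a dummy parameter. We write $\ka^+=\max(\ka,0)$. The systems $B_n$ and $C_n$ are treated as $BC_n$ with $k_2=0$ or $k_1=0$. The next statement is well known (cf.\ \cite{BHO,HOS}).

\begin{proposition}\label{p:int}
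The set $\K_1$ is open and convex. It is given by $k>-1/h$ if $R$ is simply laced with Coxeter number $h$; by $l,s>-\frac12$, $l+s>-\frac13$ for $G_2$; by $l,s>-\frac13$, $l+s>-\frac16$ for $F_4$; and for $BC_n$ by
\begin{equation}\label{e:int}
n\ka<1,\qquad a+b>(n-1)\ka^+ .
\end{equation}
\end{proposition}

\begin{proof}
Polar coordinates and induction on the rank show that $k\in\K_1$ if and only if $\operatorname{rank}R'+\sum_{\alpha\in R'}k_\alpha>0$ for every irreducible parabolic subsystem $R'$. These inequalities reduce to the ones stated.
\end{proof}

For $k\ge0$ the problem was solved by Opdam \cite{O1}, and the spectrum is purely continuous. In \cite{O2} he treated reduced $R$ with all multiplicities negative, using the residue calculus of \cite{HO}. There the Plancherel measure is obtained up to nonnegative rational constants, which are evaluated in the regular cases, and $BC_n$ is left as a problem. Honda, Oda and Shimeno \cite{HOS} then solved the case of $BC_n$ with $\ka\le0$. This leaves $BC_n$ with $\ka>0$ (outside the reduced, negative case), and $G_2$ and $F_4$ with multiplicities of opposite signs.

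We solve the problem for every $R$ and every $k\in\K_1$. The main result is Theorem \ref{t:main}. It gives the Paley--Wiener theorem, the inversion formula and the Plancherel theorem, with the explicit measure \eqref{e:nu}. The square integrable eigenfunctions are listed in Definition \ref{d:cusp}, and their norms are given in Corollary \ref{c:norm}. For $BC_n$ they are indexed by an increasing sequence of integers together with a Young diagram whose arms and legs interlace. If $\ka\le0$ the diagram is a single row, and we recover \cite{HOS}.

The method of \cite{O2} needs the spectrum to lie in a tube in which the $c$-function differs from a rational function by a holomorphic unit. On $\K_1$ as a whole this fails. We continue the inversion formula of \cite{O1} analytically in $k$, as is done in \cite{HOS} and, for double affine Hecke algebras, in \cite{CH}. We then express the continuation through Jeffrey--Kirwan residues, which can be evaluated. Some of the resulting combinatorics has precedents. Our interlacing condition is the counterpart of the criterion of Ciubotaru and Kato \cite[\S4.1]{CK} for a discrete series of an affine Hecke algebra to contain the sign representation. Related boundary bound states of the delta Bose gas are described in \cite{DKLT}. The appearance of component groups in the simply laced constants is familiar from \cite{HO,R,KO}.

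Section 2 collects facts on the eigenfunctions. Section 3 contains the residue formula, and in Section 4 we evaluate it for generic $k$. Section 5 deals with special values of $k$, and Section 6 proves the Plancherel formula.

\section{On the hypergeometric function}

With $k_{\alpha/2}=0$ if $\alpha/2\notin R$, put
\[
\tilde c(\la,k)=\prod_{\alpha\in R_+}\frac{\G(\la(\alpha^\vee)+\frac12k_{\alpha/2})}{\G(\la(\alpha^\vee)+\frac12k_{\alpha/2}+k_\alpha)},
\qquad \tilde c_0(k)=\tilde c(\rho(k),k),\qquad c(\la,k)=\frac{\tilde c(\la,k)}{\tilde c_0(k)}.
\]
The function $E_j(y)=\G(y)/\G(jy)$ is entire, and positive for $y>-1/j$. The product $\tilde c_0(k)$ telescopes. In the simply laced case it is $\prod_iE_{d_i}(k)$, where the $d_i$ are the degrees of $W$. In the other cases it is
\begin{align*}
BC_n:&\quad \textstyle\prod_{j=1}^nE_j(-\ka)E_2(k_1+k_2-(j-1)\ka),\\
G_2:&\quad E_2(l)E_2(s)E_3(l+s),\\
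F_4:&\quad E_2(l)E_3(l)E_2(s)E_3(s)E_2(2l+s)E_2(l+2s)E_4(l+s)E_2(3l+3s).
\end{align*}
Hence $\tilde c_0>0$ on $\K_1$. Fix a connected complex neighbourhood $\mathcal U$ of $\K_1$ on which $\tilde c_0\neq0$ and $\re k\in\K_1$.

Let $F(\la,k;x)$ be the hypergeometric function, normalized by $F(\la,k;0)=1$. It is holomorphic for $\la\in\fa_{\mathbb C}$, $k\in\mathcal U$ and $x$ near $\fa$, and it is $W$-invariant in $\la$ and in $x$. It satisfies $D_p(k)F=p(\la)F$ for invariant polynomials $p$, where the $D_p(k)$ form the commutative algebra of differential operators containing $L(k)$. See \cite{HS,O1}.

Write $c(\la,k)^{-1}c(-\la,k)^{-1}=C(k)\,m(\la,k)$, where for simply laced $R$, $G_2$ and $F_4$
\begin{equation}\label{e:mred}
m(\la,k)=\prod_{\alpha\in R}\frac{\G(\la(\alpha^\vee)+k_\alpha)}{\G(\la(\alpha^\vee))},\qquad C(k)=\tilde c_0(k)^2 .
\end{equation}
For $BC_n$ we use the duplication formula and take $C(k)=(4^{k_1-1}/\pi)^n\tilde c_0(k)^2$ and
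\begin{equation}\label{e:mbc}
m(\la,k)=\prod_{i,\pm}\frac{\G(a\pm\la_i)\G(b\pm\la_i)}{\G(\pm2\la_i)}
\prod_{i<j,\ \pm,\pm}\frac{\G(\pm\la_i\pm\la_j-\ka)}{\G(\pm\la_i\pm\la_j)} .
\end{equation}
The \emph{factors} of $m$ are the gamma functions displayed in these formulas.

Let $P$ be the lattice dual to $\Lambda$. If $L$ is an affine subspace of $\fa$ with rational direction $V^L$, let $\omega_L$ be the invariant measure on a translate of $iV^L$ for which $2\pi i(P\cap V^L)$ has covolume $1$. For a point it is the unit mass. Let $PW$ be the space of entire functions $\phi$ of some type $\varrho$, meaning that $|\phi(\la)|\le C_j(1+|\la|)^{-j}e^{\varrho|\re\la|}$ for all $j$. Put
\[
\F f(\la)=\int_{\fa_+}f(x)F(-\la,k;x)\delta(k;x)\,dx,\qquad
T_k(\phi)=\int_{i\fa}\phi(\la)m(\la,k)\,\omega_{\fa}\quad(k>0).
\]

\begin{theorem}[Opdam \cite{O1}]\label{t:pos}
For $k>0$ the map $\F:C_c^\infty(\fa)^W\to PW^W$ is bijective, and functions supported in $|x|\le\varrho$ correspond to functions of type $\varrho$. The inverse is
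\begin{equation}\label{e:J}
\J\phi(x)=|W|^{-1}C(k)\,T_k\big(\phi\,F(\cdot,k;x)\big).
\end{equation}
\end{theorem}

We need the estimate of \cite[Theorem 2.5]{O2} uniformly for complex $k$.

\begin{lemma}\label{l:est}
For $x$ and $k$ in compact subsets of $\fa$ and $\mathcal U$, every $x$-derivative of $F(\la,k;x)$ is bounded by $C(1+|\la|)^Me^{|x||\re\la|}$ for some $C,M$. For $f\in C_c^\infty(\fa)^W$ we have $\F f\in PW^W$, locally uniformly in $k\in\mathcal U$.
\end{lemma}

\begin{proof}
Let $G$ be the nonsymmetric eigenfunction of the Cherednik operators \cite{O1}, let $z$ be near $\fa$, and let $k>0$. The vector $\varphi(t)=(G(\la,k;tw^{-1}z))_{w\in W}$ has mean $F(\la,k;tz)$. It satisfies $\varphi(0)=(1,\dots,1)$ and
\[
\varphi'=\big(-Z/t+\operatorname{diag}(w\la(z))+Y(t)\big)\varphi,\qquad Z=\textstyle\sum_{\alpha\in R_+}k_\alpha(1-r_\alpha).
\]
Here $Y$ is holomorphic near $[0,1]$, linear in $k$ and independent of $\la$. If $j+Z$ is invertible for all integers $j\ge1$, this problem has a unique holomorphic solution. The solution is holomorphic in $k$, so its mean is still $F$.

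The power series bounds $\varphi$ at $t_0=\mathrm{const}/(1+|\la|)$. Gronwall's inequality on $[t_0,1]$ then gives $|F(\la,k;z)|\le Ct_0^{-M}\exp\max_w\re w\la(z)$. The excluded $k$ form a locally finite union of hyperplanes, and the maximum principle extends the bound across them. Cauchy's estimate on polydiscs of radius comparable to $t_0$ bounds the derivatives.

The last assertion follows from $p(\la)\F f=\F(D_p(k)f)$, which holds for $k>0$ and hence on $\mathcal U$.
\end{proof}

\section{Wave packets and residues}

Call $k\in\K$ \emph{generic} if its coordinates and $1$ are linearly independent over $\mathbb Q$. The factors in the numerator of $m$ have arguments $(v,\la)+y(k)$, with $v\in\Lambda$ and $y(k)>0$ for $k>0$. We call
\[
\ell(\la)=(v,\la)+y(k)+j\qquad(j\in\N)
\]
a \emph{polar form} with vector $v_\ell=v$ and \emph{shift} $j$.

Let $L$ be the common zero set of some polar forms with independent vectors. We regard it as a family depending on $k$. Write $L=c_L+V^L$, with centre $c_L\in V_L=(V^L)^\perp$, and put $L^{temp}=c_L+iV^L$.

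A factor of $m$ is \emph{singular} along $L$ if its argument equals some $-j\in-\N$ on $L$ for all $k$. For generic $k$ it suffices that this holds at $k$. Let $m_L$ be the restriction to $L$ of the product obtained from $m$ by replacing each singular factor by $(-1)^j/j!$. Let $r_L$ be the product of the linear parts of the singular arguments in the denominator of $m$, divided by the same product for the numerator. Near a general point of $L$, $m$ is $r_L$ times a holomorphic extension of $m_L$.

We recall the Jeffrey--Kirwan residue \cite{JK,BV}. Let $V$ be a space with a lattice, and fix finitely many lattice vectors in an open half space, viewed as linear forms. Let $\eta\in V$ lie in no proper subspace spanned by them. There is a unique linear functional $\JK_\eta$ on the germs with poles along these forms that has the following properties. It kills the homogeneous terms of degree other than $-\dim V$, and the fractions whose denominators do not span $V$. For a basis $S$ it sends $1/\prod_{v\in S}v$ to the inverse of the index of $\Z S$ if $\eta$ is in the cone spanned by $S$, and to $0$ otherwise. In degree $-\dim V$ it is the inverse Laplace transform evaluated at $\eta$. Partial fractions give three consequences.
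\begin{itemize}
\item[(R1)] $\JK_\eta$ kills a germ unless $\eta$ lies in the cone spanned by its denominators.
\item[(R2)] If the denominators are powers of the elements of a basis whose cone contains $\eta$, then $\JK_\eta$ is the iterated residue divided by the index.
\item[(R3)] $\JK$ is multiplicative on direct sums.
\end{itemize}

We apply this in $V_L$, with the lattice $\Lambda\cap V_L$. For generic $k$ the vectors of the polar forms vanishing on $L$ do lie in an open half space. Otherwise a nontrivial nonnegative rational combination of their constant terms would vanish at $k$, hence identically, which is impossible for $k>0$.

The next formula is of the type used by Paradan \cite{P} in equivariant localization.

\begin{proposition}\label{p:jk}
Let $\phi(\la,k)$ be holomorphic on $\fa_{\mathbb C}\times\mathcal U$, and rapidly decreasing in $\la$ on tubes with bounded base, locally uniformly in $k$. Then $T_k(\phi)$ continues meromorphically to $\mathcal U$. Its poles lie on rational hyperplanes, with orders locally bounded independently of $\phi$. For generic $k\in\K_1$ and a small vector $\varepsilon$ in general position,
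\begin{equation}\label{e:jk}
T_k(\phi)=\sum_L\int_{c_L+\varepsilon^L+iV^L}\JK_{c_L-\varepsilon_L}(\phi m)\,\omega_L .
\end{equation}
Here $\varepsilon_L,\varepsilon^L$ are the components of $\varepsilon$ in $V_L,V^L$, and only finitely many terms are nonzero.
\end{proposition}

\begin{proof}
Restrict $k$ to a bounded set, on which $|y(k)|<M$. Write $\phi m=\psi/\prod\ell$, with the product over all polar forms whose shift is below a large bound. By Stirling's formula, $\psi$ is holomorphic and rapidly decreasing on the tube over a ball as large as we please.

By partial fractions, $1/\prod\ell$ is a linear combination of terms $\prod_{\ell\in B}\ell^{-n_\ell}$ in which the vectors of $B$ form a basis. The coefficients are rational in $k$, with poles on rational hyperplanes. For $k>0$ we move the contour of such a term to $p_B+i\fa$, where $(v_\ell,p_B)=M$ for all $\ell\in B$. The resulting integral is holomorphic in $k$. This gives the continuation.

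Now fix a generic real $k$ and one term. For $S\subset B$ let $c_S(\varepsilon)$ be the orthogonal projection of $\varepsilon$ to the zero set $L_S$ of $S$, and write $c_S(\varepsilon)-\varepsilon=\sum_{\ell\in S}t_\ell v_\ell$. Let $I(\varepsilon)$ be the sum, over the $S$ with all $t_\ell>0$, of the integral over $c_S(\varepsilon)+iV^{L_S}$ of the residue along $L_S$. We have
\[
|c_S(\varepsilon)-\varepsilon|^2=-\sum_{\ell\in S}t_\ell\,\ell(\varepsilon).
\]
So only $S=\emptyset$ occurs for $\varepsilon=p_B$. Also, for bounded $\varepsilon$, the points $c_S(\varepsilon)$ that occur are bounded independently of the shifts. This justifies our choice of tube and proves finiteness.

Move $\varepsilon$ from $p_B$ towards $0$ along a path in general position. For fixed $S$, the $n$ functions $t_\ell$ $(\ell\in S)$ and $\ell(c_S(\varepsilon))$ $(\ell\notin S)$ are affine coordinates of $\varepsilon$, so they vanish one at a time. If $\ell\notin S$, the coefficient $t_\ell$ for $S\cup\{\ell\}$ is a negative multiple of $\ell(c_S(\varepsilon))$. Where it vanishes, the other coefficients for $S$ and $S\cup\{\ell\}$ agree. Thus the term $S\cup\{\ell\}$ appears exactly when the contour of the term $S$ crosses to the negative side of $\ell$. By the residue theorem, $I(\varepsilon)$ is constant. Summing over all terms and using (R1) and (R2) gives \eqref{e:jk}.
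\end{proof}

Call a set $S$ of polar forms with independent vectors \emph{positive} if the centre $c_S$ of its zero set lies in the closed cone spanned by these vectors. By (R1), every $L$ that contributes to \eqref{e:jk} is the zero set of a positive set. Put $k_\alpha^-=\max(-k_\alpha,0)$, and write $\rho_{R'}$ for the vector $\rho$ of a subsystem $R'$.

\begin{lemma}\label{l:hull}
Let $S$ be positive.
\begin{enumerate}
\item If $S\ne\emptyset$, there is $\ell\in S$ such that $S'=S\setminus\{\ell\}$ is positive and $\ell(c_{S'})\le0$.
\item If $S$ consists of forms $\beta^\vee+k_\beta$ with $\beta$ in a reduced subsystem $R'$, then $c_S$ lies in the convex hull of $W(R')\rho_{R'}(k^-)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Project $c_S$ orthogonally to the nearest hyperplane spanned by a facet of the cone. The projection lies in that facet, and it equals $c_{S'}$. The difference $c_S-c_{S'}$ pairs nonnegatively with $v_\ell$, so $\ell(c_{S'})\le\ell(c_S)=0$.

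(2) Let $c'$ be the point of the hull nearest to $c_S$, and suppose $v=c_S-c'\neq0$. Choose the positive roots of $R'$ so that $v$ is dominant, and put $\rho'=\rho_{R'}(k^-)$. The point $c'$ maximizes $(\cdot,v)$ on the hull. Hence $(c',v)\ge0$, and $c'$ is a convex combination of points $w\rho'$ with $wv=v$.

Since $(c_S,v)>0$, some $\beta$ occurring in $S$ has $(\beta,v)>0$. Then $w^{-1}\beta>0$ whenever $wv=v$. Every positive root $\gamma$ satisfies $\rho'(\gamma^\vee)\ge k^-_\gamma$, because $\rho'-r_\gamma\rho'$ is the sum of $k^-_\alpha\alpha$ over the inversions $\alpha$ of $r_\gamma$. Therefore $-k_\beta=c_S(\beta^\vee)>c'(\beta^\vee)\ge k_\beta^-$, which is absurd.
\end{proof}

\begin{lemma}\label{l:noshift}
Let $R$ be simply laced, $G_2$ or $F_4$, and let $k\in\K_1$. If $k\le0$, then $|\rho(k)(\beta^\vee)|<1+k_\beta$ for all $\beta\in R$. For every $k\in\K_1$, all forms in a positive set have shift $0$.
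\end{lemma}

\begin{proof}
For $k\le0$ the largest values of $|\rho(k)(\beta^\vee)|$ are as follows: $(h-1)|k|$ in the simply laced case; $|3s+2l|$ and $|2s+l|$ on the long and short coroots of $G_2$; and $|5l+6s|$ and $|3l+5s|$ on those of $F_4$. The first assertion follows from Proposition \ref{p:int}.

For the second, Lemma \ref{l:hull} and induction reduce us to the inequality
\[
|\rho_{R'}(k^-)(\beta^\vee)|<1+k_\beta\qquad(R'\text{ parabolic},\ \beta\notin R').
\]
This is trivial for $k\ge0$, and for $k\le0$ it follows from the first assertion. So let one multiplicity be $-\theta<0$ and the other positive. For $G_2$ we have $\theta<\frac12$. The left side is at most $\theta/2$ if $k_\beta<0$, and at most $3\theta/2$ otherwise.

For $F_4$ we have $\theta<\frac13$. Scale so that the coroots of negative multiplicity are the roots $\pm e_i\pm e_j$ of $D_4$. The other coroots are $\pm2e_i$ and $(\pm1,\pm1,\pm1,\pm1)$, or half of these. Then $\rho_{R'}(k^-)=\theta\rho''$, where $\rho''$ is half the sum of the positive roots of $R'\cap D_4$. If this system is of type $A_3$, we may assume by triality that $R'=R\cap e_4^\perp$ and $\rho''=(2,1,0,0)$. Otherwise $|\rho''|^2\le2$. In both cases the left side is at most $2\theta<1-\theta$ if $k_\beta<0$, and at most $3\theta<1$ otherwise.
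\end{proof}

\section{The cuspidal families}

\begin{definition}\label{d:cusp}
A \emph{cuspidal family} is a $W$-conjugate of one of the following affine functions $\la(k)$. Each comes with an open convex set $\Sigma\subset\K$ and a positive integer $g$.

\smallskip
(I) \emph{Simply laced $R$.} Take $\la(k)=kH/2$, where $H$ is the neutral element of a distinguished $\mathfrak{sl}_2$-triple in the Lie algebra with root system $R^\vee$. Here $\Sigma=\{k<0\}$, and $g$ is the order of the centralizer of the triple in the adjoint group. In type $A$ this means $\la(k)=\rho(k)$ and $g=1$.

\smallskip
(II) \emph{$BC_n$.} Choose integers
\[
0\le\mu_1\le\dots\le\mu_r<N,\qquad p_1>\dots>p_u\ge0,\qquad q_1>\dots>q_u\ge0,
\]
with $r,N\ge0$, $u\ge1$ and $r+\sum_i(p_i+q_i+1)=n$. Thus $(p\,|\,q)$ is the Frobenius symbol of a Young diagram with $n-r$ boxes. Put
\[
\xi=a+N-r\ka,\qquad P_i=p_i\ka-\xi,\qquad Q_i=q_i\ka+\xi .
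\]
The coordinates of $\la(k)$ are the numbers $a+\mu_i-(i-1)\ka$ $(1\le i\le r)$, together with the elements of the $u$ segments
\[
I_i=\{\xi-j\ka:\ -q_i\le j\le p_i\}=\{-P_i,-P_i+\ka,\dots,Q_i\}.
\]
The segments form the \emph{top}. We put $g=1$ and define $\Sigma$ by
\begin{equation}\label{e:inter}
P_1>Q_1>P_2>\dots>P_u>Q_u,\qquad P_u>0,\qquad Q_u+\xi+\ka>0\ \text{ if }q_u>0 .
\end{equation}
We call the family a \emph{row} if $u=1$ and $q_1=0$.

\smallskip
(III) \emph{$G_2$ and $F_4$.} The families are those in the table, with $\Sigma=\{t_i<0\text{ for all }i\}$. For $G_2$ we list the values of $\la$ on the short and the long simple coroot. For $F_4$ we use coordinates in which the coroots are $\pm e_i\pm e_j$, $\pm e_i$ and $\frac12(\pm1,\pm1,\pm1,\pm1)$.
\[
\begin{array}{c|l|l|c}
 &\la&t_1,\dots,t_n&g\\ \hline
\mathsf g_1&(s,\ l)&2s+l,\ \ 3s+2l&1\\
\mathsf g_2&(s,\ -l)&2s-l,\ \ 2l-3s&1\\
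\mathsf g_3&((s-l)/2,\ l)&s,\ \ l&2\\ \hline
\mathsf f_1&(3l+5s,\ 2l+s,\ l+s,\ s)&5l+6s,\ \ 3l+4s,\ \ 2l+3s,\ \ 3l+5s&1\\
\mathsf f_2&(5s,\ s+l,\ s,\ s-l)&l+6s,\ \ l-6s,\ \ s,\ \ s&1\\
\mathsf f_3&(2l+3s,\ l+s,\ s,\ s-l)&3l+4s,\ \ 3l+2s,\ \ l+3s,\ \ 2l+3s&1\\
\mathsf f_4&(3l-5s,\ 2l-s,\ l-s,\ -s)&5l-6s,\ \ 3l-4s,\ \ 3s-2l,\ \ 5s-3l&1\\
\mathsf f_5&(l+3s,\ s,\ s-l,\ s-2l)&3l-2s,\ \ 3l+2s,\ \ 3s-l,\ \ l+3s&1\\
\mathsf f_6&(2l-3s,\ l-s,\ -s,\ -s-l)&3l-4s,\ \ 3l-2s,\ \ 3s-l,\ \ 3s-2l&1\\
\mathsf f_7&(3l+s,\ 2l-s,\ l-s,\ s)&l,\ \ l,\ \ s-3l,\ \ 3l+s&1\\
\mathsf f_8&(2s,\ l,\ l,\ 0)&l,\ \ l,\ \ s,\ \ s&6
\end{array}
\]
For a parabolic subsystem $B_2$, $B_3$ or $C_3$ of $F_4$, write the coroots as $\pm e_i\pm e_j$ and either $\pm e_i$ or $\pm2e_i$. Its cuspidal families are those of (II) with $N=0$. Here $a$ is the multiplicity belonging to the coroots $e_i$, or half of that belonging to $2e_i$.
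\end{definition}

In (II), the inequalities \eqref{e:inter} force $\ka>0$ unless the family is a row. Each bounded set of parameters meets only finitely many of the sets $\Sigma$.

\begin{definition}
Choose a parabolic subsystem $R_L\subset R$, possibly empty, and a cuspidal family for each of its irreducible components. Let $c_L(k)$ be the sum of these families. We call $L=c_L+R_L^\perp$ \emph{admissible}. Let $\Sigma_L$ be the intersection of the sets $\Sigma$, and $g_L$ the product of the integers $g$. Let $W_L$ be the group that fixes $L$ pointwise for generic $k$.
\end{definition}

\begin{proposition}\label{p:gen}
Let $k\in\K_1$ be generic, and let $\phi$ be as in Proposition \ref{p:jk}. Then
\begin{equation}\label{e:gen}
T_k(\phi)=\sum_{L\ \mathrm{admissible},\ k\in\Sigma_L}\pm\frac{|W_L|}{g_L}\int_{L^{temp}}\phi\,m_L\,\omega_L ,
\end{equation}
with signs that depend only on the orbit of $L$. In each term, $m_L$ has no pole on $L^{temp}$, and $-c_L\in W(R_L)c_L$.
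\end{proposition}

The signs will be fixed later by positivity. We first compute one residue. Let $X$ be a finite set with a \emph{content} function $j:X\to\Z$, and let $f_j$ be the number of elements of content $j$. Put
\[
r_X=\prod_{\sigma\ne\tau,\ j(\sigma)=j(\tau)}(z_\sigma-z_\tau)\prod_{j(\sigma)=0}z_\sigma^{-1}\prod_{j(\tau)=j(\sigma)+1}(z_\tau-z_\sigma)^{-1},
\qquad \eta_\sigma=j(\sigma)\ka-\xi ,
\]
where $\xi$ and $\ka$ are linearly independent over $\mathbb Q$.

\begin{lemma}\label{l:young}
We have $\deg r_X\ge-|X|$. Equality holds exactly when the multiset of contents is the union of the intervals $[-q_i,p_i]$ for a Frobenius symbol $(p\,|\,q)$. Assume that it holds.
\begin{enumerate}
\item If all $\eta_\sigma>0$, then $\JK_\eta(r_X)$ is $1$ for a row and $0$ otherwise.
\item If $\ka>0$, then $\JK_\eta(r_X)$ is $\pm\prod_jf_j!$ if \eqref{e:inter} holds, and $0$ otherwise.
\end{enumerate}
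\end{lemma}

\begin{proof}
The first assertion follows from
\[
\deg r_X+|X|=\tfrac12\sum_j(f_j-f_{j+1})^2-f_0\ \ge\ \tfrac12\sum_j|f_j-f_{j+1}|-f_0\ \ge\ 0 .
\]
Assume equality, and let $\Delta_j$ be the Vandermonde product in the variables of content $j$. The quotient of $\Delta_j\Delta_{j+1}$ by the product of the differences between contents $j+1$ and $j$ is, up to sign, a Cauchy determinant. It is bordered by a line of ones if $f_j\ne f_{j+1}$.

Expand all these determinants. Each term corresponds to a partition of $X$ into $u$ chains with contents $[-q_i,p_{w(i)}]$, for some $w\in S_u$. The term is $\pm$ the product over the chains of $z_0^{-1}\prod_j(z_{j+1}-z_j)^{-1}$, where $z_j$ is the variable of content $j$ in the chain. The group $\prod_jS_{f_j}$ fixes $r_X$. It permutes the terms with a given $w$ simply transitively, preserving their signs. Interchanging two variables of content $0$ in just one of the two determinants that contain them changes both the sign and the parity of $w$. Therefore
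\[
\JK_\eta(r_X)=\pm\prod_jf_j!\cdot\det(\chi_{ii'}),
\]
where $\chi_{ii'}$ is $1$ if $\eta$ lies in the cone of the chain $[-q_i,p_{i'}]$, and $0$ otherwise.

The cone condition for a chain says that the sum of $\eta$ over the chain is positive, that its sums over $[j,p_{i'}]$ are positive for $j>0$, and that its sums over $[-q_i,j]$ are negative for $j<0$. If all $\eta_\sigma>0$, this holds exactly when $q_i=0$. This proves (1).

If $\ka>0$, then $\eta$ increases with the content. The condition becomes $P_{i'}>Q_i$, together with $Q_i+\xi+\ka>0$ if $q_i>0$. So each row of the matrix $(\chi_{ii'})$ consists of ones followed by zeros, and the number of ones weakly increases along the nonzero rows. The determinant is nonzero exactly when the $i$-th row has $i$ ones for every $i$, and then it is $1$. This is \eqref{e:inter}. Indeed $P_u>0$ follows from $P_u>Q_u$ and $P_u+Q_u\ge0$, and for $i<u$ the second condition follows from $Q_i>P_u\ge-\xi$.
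\end{proof}

\begin{proof}[Proof of Proposition \ref{p:gen} for $BC_n$]
\emph{Step 1: the possible subspaces.} View a positive set as a graph on $\{1,\dots,n\}$. The forms in two variables are its edges. The forms in one variable are its \emph{anchors}, of kind $a$ or $b$. Each connected component is either a tree with at most one anchor, or has one cycle and no anchor. The components are mutually orthogonal, so any union of them is positive.

We claim that a positive set $S$ without $a$-anchors has no $b$-anchors and no nonzero shifts. Take $\ell$ and $S'$ as in Lemma \ref{l:hull}(1). By induction, $S'$ consists of unshifted edges. They span a parabolic subsystem of $D_n$, which is a product of blocks $A_{m-1}$ and at most one block $D_m$. By Lemma \ref{l:hull}(2), the coordinates of $c_{S'}$ are at most $(m-1)\ka^+/2$ and $(m-1)\ka^+$ in absolute value on these blocks respectively.

The form $\ell$ does not lie within the block $D_m$, by independence. If it were a shifted edge, we would have $\ell(c_{S'})\ge1-n\ka^+>0$. If it were a $b$-anchor, we would have $\ell(c_{S'})\ge b-(n-1)\ka^+/2>0$, by \eqref{e:int} and $a\le b$. This proves the claim.

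So let $L$ contribute to \eqref{e:jk}. After sign changes, its coordinates fall into blocks of three kinds:
\begin{itemize}
\item[(i)] for each tree without anchor, coordinates in $\theta+\ka\Z$, where $\theta$ is a free parameter;
\item[(ii)] the coordinates in components with a cycle, which lie in $\frac12\ka\Z$;
\item[(iii)] the coordinates $\la_\sigma=a+\pi(\sigma)-j(\sigma)\ka$ in anchored components. Here the \emph{levels} $\pi(\sigma)$ and the contents $j(\sigma)$ are integers, and any two contents differ by at most $n-1$.
\end{itemize}
Since $k$ is generic, no singular factor involves two blocks. By (R3) we may treat the blocks separately.

\emph{Step 2: blocks of kinds (i) and (ii).} Take a block of kind (i) with $m$ coordinates, $f_j$ of them equal to $\theta+j\ka$. Its factor in $r_L$ has degree $-m+\frac12\sum(f_j-f_{j+1})^2$, on a space of dimension $m-1$. So it contributes only if it is a string $\theta,\theta+\ka,\dots,\theta+(m-1)\ka$. For $m\ge2$ the residue of a string is $1$ if $\ka>0$, and $0$ otherwise.

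In a block of kind (ii) with $m>0$ coordinates, let $f(y)$ be the multiplicity of $y$ among the numbers $\pm\la_\sigma$. The degree is
\[
-m+\tfrac14\sum_y(f(y)-f(y-\ka))^2+\tfrac12f(0)+\tfrac12f(\ka/2)>-m .
\]
So there is no such block.

\emph{Step 3: the block of kind (iii).} Let $-z_\sigma$ be the displacement of $\la_\sigma$, so that $\eta_\sigma=-\la_\sigma$. This vector lies on no wall, so $\varepsilon$ plays no role. Up to sign, the factor of $r_L$ has
\begin{itemize}
\item[] a pole $z_\sigma$ (an anchor) if $j(\sigma)=0$ and $\pi(\sigma)\ge0$;
\item[] a pole $z_\tau-z_\sigma$ (an arrow $\sigma\to\tau$) if $j(\tau)=j(\sigma)+1$ and $\pi(\tau)\ge\pi(\sigma)$;
\item[] a zero $z_\tau-z_\sigma$ if $\tau\ne\sigma$, $j(\tau)=j(\sigma)$ and $\pi(\tau)\ge\pi(\sigma)$.
\end{itemize}
Suppose the residue is nonzero. By (R1), the sum of $\eta$ is nonnegative over every set that no arrow leaves.

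If $\ka<0$, the coordinates increase along arrows. Taking the set of positive coordinates, we see that all $\eta_\sigma>0$. If $\ka>0$, we take the highest level, and find $\la_\tau<0$ for some $\tau$ in it. For $\sigma$ in a lower level we then have $\la_\sigma\le\la_\tau-1+(n-1)\ka<0$. In both cases $\eta_\sigma>0$ below the highest level. The same arguments show that this holds for a family (II) with $k\in\Sigma$.

Let $X'$ be the lowest level, and suppose that the rest $X''$ is nonempty. No arrow enters $X'$ from $X''$, and $\eta>0$ on $X'$. Hence $X'$ carries an anchor, so its level is nonnegative. Write the germ as $r_{X'}(z')\psi(z',z'')$.

By (R1), $\JK_\eta$ kills a fraction unless every $\sigma\in X'$ carries an anchor or the head of an arrow among its denominators. No such denominator occurs in $\psi$. Now
\[
\psi(z',z'')-\psi(0,z'')=\sum_{\sigma\in X'}z_\sigma\psi_\sigma,
\]
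where the $\psi_\sigma$ have poles only along the poles of $\psi$ and the forms $z_\tau$, $\tau\in X''$. (Adding the latter forms preserves the half space condition.) The function $z_\sigma r_{X'}$ has degree $>-|X'|$, so it is a sum of fractions with fewer than $|X'|$ distinct denominators. These terms are therefore killed, and (R3) gives
\[
\JK_\eta\big(r_{X'}\psi\big)=\JK_{\eta'}(r_{X'})\,\JK_{\eta''}\big(\psi(0,z'')\big).
\]

By Lemma \ref{l:young}(1), $X'$ must be a row, with contents $0,\dots,|X'|-1$. Setting $z'=0$ gives each $\tau\in X''$ one pole $z_\tau$ if $0\le j(\tau)\le|X'|$, and one zero $z_\tau$ if $0\le j(\tau)<|X'|$. So $\psi(0,z'')$ has the shape we started with, except that the anchors have moved to content $|X'|$.

We repeat this until only the highest level is left, and apply Lemma \ref{l:young} to it. The residue is nonzero exactly for the families (II) with $k\in\Sigma$. It then equals $\pm|W_L|$ times evaluation of the holomorphic factor.

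\emph{Step 4: the contours.} It remains to move $\varepsilon^L$ to $0$. Consider a factor that is not constant on $L$ and has a pole at $c_L$. By genericity it involves only coordinates of the strings, and neither $a$ nor $b$. For the coordinates $x,y$ of one string, the product
\[
\prod_{x<y}\frac{\G(x+y-\ka)}{\G(x+y)}\prod_x\frac1{\G(2x)}=\prod_x\frac1{\G(x+x_{\max})}
\]
has no poles, and the same holds with the signs reversed. For two strings centred at $0$, the equation $x-y=\ka$ has no more solutions than $x=y$. Hence no polar hyperplane of $m_L$ passes through $c_L$, and none meets $L^{temp}$. The relation $-c_L\in W(R_L)c_L$ is clear.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:gen} for the other root systems]
By Lemma \ref{l:noshift} and genericity, the singular factors along a contributing $L$ have argument $0$. We use three results from \cite{HO} and \cite[Theorems 1.1--1.3]{O3}.
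\begin{itemize}
\item[] For every $L$, the number of roots with $\alpha^\vee+k_\alpha=0$ on $L$, minus the number with $\alpha^\vee=0$ on $L$, is at most $\operatorname{codim}L$. In case of equality $L$ is called residual.
\item[] If $L$ is residual, then $-c_L\in W(R_L)c_L$.
\item[] The centre of a residual subspace of positive dimension is not a residual point.
\end{itemize}
By the first result only residual subspaces contribute, and $\JK(\phi m)=\JK(r_L)\,\phi m_L$ for them. If $m_L$ had a pole along a hyperplane $L'\subset L$ through $c_L$, then $L'$ would be residual with the same centre. This contradicts the third result for the parabolic subsystem of roots constant on $L'$. So we may move $\varepsilon^L$ to $0$. By (R3) it remains to compute $\JK(r_L)$ when $L$ is a residual point of an irreducible system.

For $B_2$, $B_3$ and $C_3$, the computation for $BC_n$ applies with a single level. Here $u=1$, and the denominators of $r_L$ form a basis of the coroot lattice.

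For $G_2$ and $F_4$, the generic residual points are those of the table (see \cite[\S4]{HO} or \cite[\S6]{OS}). Except for $\mathsf f_8$, each is regular and satisfies exactly $n$ equations $\la(\beta_i^\vee)=k_{\beta_i}$. The $t_i$ are positive multiples of the coordinates of $\la$ in the basis $\beta_i^\vee$, and $g$ is the index of the lattice that this basis spans. Since the polar vectors are the $-\beta_i^\vee$, these cases follow.

For $\mathsf f_8$, let $-z$ be the displacement. Put $p=(z_2+z_3)/2$, $q=z_1/2$, $x=(z_2-z_3)/2$ and $y=z_4/2$. Then $\eta=-2lp-4sq$, and $r_L$ is
\begin{multline*}
\frac{16x^2y^2}{\prod_{\pm,\pm}(p\pm x\pm2y)(q\pm x\pm y)}\\
=\frac12\Big(\frac1{p^2-(x+2y)^2}-\frac1{p^2-(x-2y)^2}\Big)\Big(\frac1{q^2-(x+y)^2}-\frac1{q^2-(x-y)^2}\Big).
\end{multline*}
The cone of each of the four fractions contains $\eta$ exactly when $l,s<0$. The two with a plus sign have index $1$, and the other two have index $3$. The residue is therefore $\frac12(2-\frac23)=\frac46=|W_L|/g$.

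Finally let $R$ be simply laced. If $k>0$, the only positive set is the empty one. Let $k<0$. The residual points are the $|k|H/2$ with $H$ as in (I) \cite{HO,O3}. Grade the Lie algebra by $\operatorname{ad}H$. Let $G_0$ be the centralizer of $H$ in the adjoint group, with maximal compact subgroup $K$, maximal torus $T\subset K$ and roots $R_0$. Then $r_L=\prod_{\alpha\in R_0}\alpha/\prod\beta$, where $\beta$ runs over the weights of $\mathfrak g_2$. Hence
\[
\JK_\eta(r_L)=\prod_{\alpha\in R_0}\partial_\alpha\,D(\eta),
\]
where $D$ is the Duistermaat--Heckman density of $T$ on $\mathfrak g_2$.

The moment map of $K$ on $\mathfrak g_2$ is $\Phi(v)=[v,v^*]$, and its $H$-component is proper. For a regular value $\eta$ in the positive chamber of $R_0$, the nonabelian Duistermaat--Heckman formula \cite{GP,JK} says that $\prod_{\alpha\in R_{0,+}}(-\partial_\alpha)D(\eta)$ is the symplectic volume of the orbifold $\Phi^{-1}(\eta)/T$.

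Every $v\in\Phi^{-1}(H)$ gives an $\mathfrak{sl}_2$-triple $(v,H,v^*)$, and such $v$ exist. They lie in one $G_0$-orbit by the theorem of Mal'cev and Kostant, and hence in one $K$-orbit by the Kempf--Ness theorem. The stabilizer is finite, of order $g$, so $H$ is a regular value. By the local normal form, for $\eta$ near $H$ the space $\Phi^{-1}(\eta)/T$ is the quotient of the coadjoint orbit of $\eta$ by this stabilizer. Its volume is
\[
g^{-1}\prod_{\alpha\in R_{0,+}}\frac{(\eta,\alpha)}{(\rho_0,\alpha)},
\]
where $\rho_0$ is half the sum of $R_{0,+}$. Applying $\prod_{\alpha\in R_{0,+}}\partial_\alpha$ once more gives $|W(R_0)|/g=|W_L|/g$. By $W(R_0)$-invariance and homogeneity, $\JK(r_L)=\pm|W_L|/g$ for every small $\varepsilon$, with one and the same sign.
\end{proof}

\section{Special multiplicities}

Write $m_L=d_L(k)\mu_L(\la,k)$, where $d_L$ collects the factors that are constant on $L$. It is a meromorphic function of $k$, and it is the product of the corresponding functions for the components of $R_L$. A \emph{generic ray} is a set of points $k+\epsilon v$, $\epsilon\downarrow0$, where the coordinates of $v$ are independent over $\mathbb Q$. All but countably many of its points are generic.

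\begin{proposition}\label{p:spec}
Let $L$ be admissible and $k\in\K_1$.
\begin{enumerate}
\item If $k\in\Sigma_L$, then $d_L$ is analytic and nonzero at $k$.
\item If $k\in\partial\Sigma_L$, then $d_L\to0$ along every generic ray from $k$.
\item If $k\in\partial\Sigma_L$ and $\dim L>0$, there is an admissible $M$ with $R_M\subset R_L$, $k\in\Sigma_M$ and $c_M(k)=c_L(k)$.
\item Two nonconjugate cuspidal families whose sets $\Sigma$ contain $k$ have nonconjugate values at $k$.
\end{enumerate}
\end{proposition}

\begin{proof}
It suffices to treat a cuspidal family of an irreducible system, and (3) is not needed for $G_2$ and $F_4$ themselves. The duplication formula reduces $B_2,B_3,C_3\subset F_4$ to $BC_n$. We write $d$ for $d_L$.

\emph{Simply laced systems, $G_2$ and $F_4$.} Use
\[
\frac{\G(y+k_\alpha)}{\G(y)}=\frac y{y+k_\alpha}\cdot\frac{\G(1+y+k_\alpha)}{\G(1+y)}.
\]
If $k\le0$ and $k\in\overline\Sigma$, the last quotient is analytic and positive at $y=\la(k)(\alpha^\vee)$, by Lemmas \ref{l:hull}(2) and \ref{l:noshift}. The product of the rational factors, with the identically vanishing ones omitted, is a nonzero constant times $k^n$ in case (I). In case (III) it telescopes to a nonzero constant times $t_1\cdots t_n$. This proves (1) and (2) for $k\le0$.

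Only for $\mathsf g_1,\mathsf f_1,\mathsf f_3$ does $\overline\Sigma$ leave the quadrant $k\le0$. For these, the gamma products telescope to $d^{-1}=\pm U\prod_i\G(-t_i)$, where
\begin{align*}
U(\mathsf g_1)&=\tilde c_0(k)E_3(-s),\qquad U(\mathsf f_1)=\tilde c_0(k)E_4(-s)E_2(-l-3s),\\
U(\mathsf f_3)&=E_2(l)E_3(l)E_2(s)E_3(s)E_2(2l+s)E_4(l+s)E_4(-s)E_2(l-s)\,\frac{\G(-l-s)\G(-l-2s)}{\G(2l+2s)\G(2l+4s)} .
\end{align*}
Each $U$ is analytic and nonzero on $\overline\Sigma\cap\K_1$. Indeed, on that set $s<\frac14$ for $\mathsf g_1$; $s<\frac15$ and $l+3s<\frac4{15}$ for $\mathsf f_1$; and $s<\frac19$, $l+s\le0$, $l+2s\le0$ for $\mathsf f_3$. This completes (1) and (2).

In case (I), the boundary is $k=0$, so (3) holds with $M=\fa$, and (4) is clear. In case (III), (4) follows by comparing $(\la,\la)$. For $\mathsf f_1,\dots,\mathsf f_8$ its values are
\begin{gather*}
14l^2+36ls+28s^2,\quad 2l^2+28s^2,\quad 6l^2+12ls+12s^2,\quad 14l^2-36ls+28s^2,\\
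6l^2+12s^2,\quad 6l^2-12ls+12s^2,\quad 14l^2+4s^2,\quad 2l^2+4s^2 .
\end{gather*}
For $\mathsf g_1,\mathsf g_2,\mathsf g_3$ they are proportional to $12s^2+12sl+4l^2$, $12s^2-12sl+4l^2$ and $3s^2+l^2$. No two of them agree on the intersection of their sets $\Sigma$.

\emph{$BC_n$, parts (1) and (2).} Let $k\in\overline\Sigma\cap\K_1$, and let $X$ be the multiset of coordinates of $\la(k)$. Each $x\in X$ satisfies $a-(n-1)\ka^+\le x\le(n-1)\ka^+/2$. Hence $b\pm x>0$, and $a<b$. Let $\chi$ be the indicator function of $-\N$. The net number of factors with a pole is
\[
\iota(a;X)=\sum_{x\in X,\ \pm}\big(\chi(a\pm x)-\chi(\pm2x)\big)+\sum_{\{x,y\}\subset X,\ \pm,\pm}\big(\chi(\pm x\pm y-\ka)-\chi(\pm x\pm y)\big).
\]
We claim that $\iota=n$ on $\Sigma$ and $\iota<n$ on $\partial\Sigma$. Granting this, $d$ has order $n-\iota$ along a generic ray, which gives (2). It also gives (1), since the divisor of $d$ is a locally finite union of real hyperplanes, and none of them can meet $\Sigma\cap\K_1$.

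If $\ka=0$, all $x\in X$ lie in $a+\N$ and are $\le0$, so $\iota=n-\#\{x=0\}$. Moreover $k\in\Sigma$ exactly when $\xi<0$. This proves the claim for $\ka=0$.

For $\ka\neq0$ we use two rules. First, $\iota(a;X)=\iota(a';X)$ if $a'\in a+\N$ and $a'+|x|<1$ for all $x\in X$. Second, let $X'=\{a',a'-\ka,\dots,a'-(m-1)\ka\}$, and suppose $-x>|y|+\ka^+$ for all $x\in X'$ and $y\in X''$. Then the mixed terms containing $-x$ vanish and those containing $+x$ telescope, so
\[
\iota(a';X'\cup X'')=\iota(a';X')+\iota(a'-m\ka;X'').
\]

If $\ka<0$, the family is a row with coordinates $x_1<\dots<x_n\le0$, and $k\in\Sigma$ exactly when $x_n<0$. The rules give $\iota=\sum_i\iota(x_i;\{x_i\})$. This is $n$ if $x_n<0$ and $n-1$ otherwise.

Let $\ka>0$. Every $y$ in the top has $|y|\le P_1\le(n-r-1)\ka-\xi$. Every other coordinate $x$ satisfies
\begin{equation}\label{e:gap}
-x\ge1-r\ka-\xi>P_1+\ka .
\end{equation}
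Also $x<y-\ka$ whenever $x$ has lower level than $y$. The rules therefore make $\iota$ additive over the levels, and each lower level is a row satisfying \eqref{e:inter}. We may thus assume $r=0$ and $a=\xi$.

The terms of $\iota$ with arguments $\xi-x$, $x-y-\ka$ and $x-y$ have arguments $j\ka$ with $|j|\le n$. Since $n\ka<1$, they add up to $-\deg r_X=n$. For the other terms we use $0\le P_i+Q_i<1-\ka$. Those within the segment $I_i$ telescope to
\[
\sum_{x\in I_i}\big(\chi(\xi+x)-\chi(Q_i+x)-\chi(P_i-x)\big).
\]
The last term contributes $-1$ if $P_i=Q_i$, and $0$ otherwise. The first two cancel if $q_i=0$. If $q_i>0$, then $Q_i\ge\xi+\ka$ and $Q_i\ge-\xi-\ka$. So their arguments exceed $-1$, and they contribute $\mathbf 1_{I_i}(-\xi)-\mathbf 1_{I_i}(-Q_i)$. This is $-1$ if $Q_i+\xi+\ka=0$, and $0$ otherwise.

For $i<i'$, the terms between $I_i$ and $I_{i'}$ telescope to
\[
\sum_{y\in I_{i'}}\big(\chi(y-P_i-\ka)+\chi(-y-Q_i-\ka)-\chi(Q_i+y)-\chi(P_i-y)\big).
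\]
Here $|y|\le P_{i'}\le Q_i\le P_i$, so the first two arguments lie in $(-1,0)$. The sum is $0$ if $P_{i'}<Q_i$, and negative if $P_{i'}=Q_i$. Finally, $P_u=0$ implies $P_u=Q_u$. This proves the claim.

\emph{$BC_n$, part (3).} If $\ka\le0$, deleting the zero coordinates leaves a row satisfying \eqref{e:inter}, or nothing. If $\ka>0$, we remove from $X$ a string centred at $0$, as follows.
\begin{itemize}
\item[] If $P_i=Q_i$, remove $I_i$.
\item[] If $Q_i=P_{i+1}$, remove the string from $-P_{i+1}$ to $Q_i$. The rest of $I_i\cup I_{i+1}$ is the segment from $-P_i$ to $Q_{i+1}$.
\item[] If $q_u>0$ and $Q_u+\xi+\ka=0$, remove the string from $\xi+\ka$ to $Q_u$.
\end{itemize}
What remains is of the form (II) and satisfies \eqref{e:inter} weakly. We repeat this until the inequalities are strict or the top is exhausted. In the latter case the lower levels, if there are any, form a row satisfying \eqref{e:inter}. The removed strings and the remainder define $M$.

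\emph{$BC_n$, part (4).} If $\ka\le0$, the coordinates are negative and ordered, and they determine the integers in (II).

Let $\ka>0$. The absolute values of the elements of the top have gaps at most $\ka$. By \eqref{e:gap}, the multiset $\{|x|:x\in X\}$ therefore determines $r$, $P_1$ and the lower coordinates. The latter are distinct modulo $1$, so they determine the $\mu_i$. Next, $\xi$ is determined by $\xi\equiv a-r\ka\bmod1$ and $0\le\xi+P_1<1$.

Let $f$ be the multiplicity function of the union of the top and its negative. The points $y>-\ka/2$ with $f(y)>f(y+\ka)$ are the numbers $P_i$ and $Q_i$, with the possible exception of $Q_u=\xi$. The parity of their number shows whether this exception occurs. Hence $(p\,|\,q)$ is determined.
\end{proof}

\section{The inversion formula and the Plancherel formula}

For $k\in\K_1$ define the $W$-invariant measure
\begin{equation}\label{e:nu}
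\nu_k=\frac{C(k)}{|W|}\sum_{L\ \mathrm{admissible},\ k\in\Sigma_L}\frac{|W_L|}{g_L}\,|m_L(\la,k)|\,\omega_L ,
\end{equation}
where the term $L$ is supported on $L^{temp}$. The sum is finite. By Proposition \ref{p:spec}(1), each density is defined and positive almost everywhere.

\begin{theorem}[Plancherel theorem]\label{t:main}
Let $R$ be any irreducible root system, and let $k$ be any real multiplicity function for which $\delta(k;\cdot)$ is locally integrable. The densities in \eqref{e:nu} are polynomially bounded. The map $\F:C_c^\infty(\fa)^W\to PW^W$ is bijective, with inverse
\begin{equation}\label{e:inv}
\J\phi(x)=\int\phi(\la)F(\la,k;x)\,d\nu_k(\la),
\end{equation}
and it extends to a unitary isomorphism $L^2(\fa_+,\delta(k;x)dx)\to L^2(\nu_k)^W$.
\end{theorem}

\begin{proof}
\emph{Step 1: generic $k$.} By Lemma \ref{l:est} and Proposition \ref{p:jk}, the right side of \eqref{e:J} continues meromorphically in $k$, with values in $C^\infty(\fa)^W$. For $k>0$ we know that $\J\phi$ is supported in $|x|\le\varrho$ if $\phi$ has type $\varrho$, that $\F\J\phi=\phi$, and that $\J\F f=f$. These statements persist at all generic $k\in\K_1$.

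By Proposition \ref{p:gen}, $\J$ is given by \eqref{e:inv} with a $W$-invariant measure $\nu$ in place of $\nu_k$, obtained by replacing $|m_L|$ by $\pm m_L$. Let $Y$ be the union of the sets $L^{temp}$. On $Y$ we have $-\bar\la\in W\la$. So Fubini's theorem gives
\begin{equation}\label{e:pars}
\int_{\fa_+}|f|^2\delta(k;x)\,dx=\int|\F f|^2\,d\nu .
\end{equation}

The restriction of $PW^W$ to $Y/W$ is an algebra that separates points and vanishes nowhere. It is closed under complex conjugation, again because $-\bar\la\in W\la$. By the Stone--Weierstrass theorem it is dense in $C_0(Y/W)$. Applying \eqref{e:pars} with $\F f=\phi\phi_0$, we see that the finite measure $|\phi_0|^2\nu$ is nonnegative for every $\phi_0\in PW^W$. Hence $\nu\ge0$. The terms of $\nu$ are mutually singular, so $\nu=\nu_k$.

\emph{Step 2: uniform bounds near an arbitrary $k$.} Approach $k\in\K_1$ through generic points $k_\epsilon=k+\epsilon v$ of a generic ray. (For $BC_n$ we choose the ray so that $a<b$ on it.) For small $\epsilon$, the set of $L$ with $k_\epsilon\in\Sigma_L$ does not depend on $\epsilon$. It contains every $L$ with $k\in\Sigma_L$, and its other members have $k\in\partial\Sigma_L$.

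The masses that the $\nu_{k_\epsilon}$ give to a compact set are bounded. To see this, apply \eqref{e:pars} to a function $f\ge0$ supported so near $0$ that $\F f$ is bounded away from zero on that set.

Divide the factors of $\mu_L$ into classes, putting two factors in the same class if their linear parts are proportional on $V^L$. On $L^{temp}$ the product over a class is a function of one real linear coordinate $t$. For $|t|\ge1$ it is polynomially bounded, uniformly in $\epsilon$, by Stirling's formula.

Let $e(k)$ be the number of factors of the class in the denominator whose argument at $c_L(k)$ lies in $-\N$, minus the same number for the numerator. Let $e_0$ be its value for generic multiplicities. Then $e_0\ge0$ by Proposition \ref{p:gen}. For $|t|\le1$, the absolute value of the product at $k_\epsilon$ is comparable to
\begin{equation}\label{e:class}
|t|^{e_0}(\epsilon+|t|)^{e(k)-e_0}.
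\end{equation}

We claim that $e(k)\ge0$ for every class. If $k\in\Sigma_L$, then $d_L(k)\ne0$. By Fatou's lemma, the product of the functions $|t|^{e(k)}$ over all classes is then locally integrable. As the exponents are integers, they are nonnegative. If $k\in\partial\Sigma_L$, take $M$ as in Proposition \ref{p:spec}(3). Each class for $L$ is a union of classes for $M$, and $c_L(k)=c_M(k)$. So each exponent for $L$ is a sum of exponents for $M$, and these are nonnegative by the case just treated.

By \eqref{e:class}, the functions $\mu_L(\cdot,k_\epsilon)$ are polynomially bounded on $L^{temp}$, uniformly in $\epsilon$.

\emph{Step 3: the limit.} By Proposition \ref{p:spec}(1) and (2), the terms with $k\in\Sigma_L$ converge to those of $\nu_k$, and the other terms tend to $0$. By Lemma \ref{l:est} and dominated convergence, the wave packets \eqref{e:inv} at $k_\epsilon$ converge in $C^\infty(\fa)$ to the wave packet at $k$. The weights $\delta(k_\epsilon;\cdot)$ have a common locally integrable majorant. Hence the support property, the identities $\F\J\phi=\phi$ and $\J\F f=f$, and \eqref{e:pars} all hold at $k$, with the measure $\nu_k$.

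Thus $\F$ extends to an isometry whose image is closed and contains $PW^W$. Suppose that $\psi\in L^2(\nu_k)^W$ is orthogonal to $PW^W$. For each $\phi_0\in PW^W$, the finite measure $\phi_0\bar\psi\,\nu_k$ annihilates $PW^W$. By the density statement of Step 1 it is zero. Hence $\psi=0$, and $\F$ is onto.
\end{proof}

\begin{corollary}\label{c:norm}
Let $k\in\K_1$. The function $F(\la,k;\cdot)$ is square integrable if and only if $\la=\la(k)$ for a cuspidal family $L$ with $k\in\Sigma_L$. The family is unique up to conjugacy, and
\[
\int_{\fa_+}|F(\la(k),k;x)|^2\delta(k;x)\,dx=\frac{g_L}{C(k)\,|d_L(k)|}.
\]
Here $d_L(k)$ is the product \eqref{e:mred} or \eqref{e:mbc} at $\la=\la(k)$, with each factor that is identically $\G(-j)$ replaced by $(-1)^j/j!$.
\end{corollary}

\begin{proof}
The atoms of $\nu_k$ are the points $\la(k)$ in the statement. An orbit of cuspidal families has $|W|/|W_L|$ members. So Proposition \ref{p:spec}(4) gives $\nu_k(W\la(k))=C(k)|d_L(k)|/g_L$.

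Let $\la$ be an atom, and let $f_0$ be the inverse transform of the indicator function of $W\la$. Then $(f,f_0)=\nu_k(W\la)\F f(\la)$ for all test functions $f$. Hence $f_0=\nu_k(W\la)F(\la,k;\cdot)$, and the formula for the norm follows.

Conversely, suppose that $F(\la,k;\cdot)$ is square integrable, and let $\psi\neq0$ be its transform. Then $\phi(-\bar\la)=\int\phi\bar\psi\,d\nu_k$ for all $\phi\in PW^W$. Replace $\phi$ by $p\phi$, where $p$ is an invariant polynomial. We find that $(p-p(-\bar\la))\bar\psi=0$ almost everywhere. So $\psi$ is concentrated on the orbit of $-\bar\la$. This point is therefore an atom, and it is conjugate to $\la$.
\end{proof}

\begin{example}
For $BC_2$ with $\ka>0$, the square integrable hypergeometric functions have the following parameters, with $\mu,N\in\N$:
\[
\begin{array}{ll}
(a+\mu,\ a+N-\ka)&\text{with }\mu<N\text{ and }a+N<\ka,\\
(a+N,\ a+N-\ka)&\text{with }a+N<\ka/2,\\
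(a+N,\ a+N+\ka)&\text{with }-\ka<a+N<-\ka/2 .
\end{array}
\]
The first diagram with $u=2$ occurs for $BC_4$. It gives the singular point $(\xi+\ka,\xi,\xi,\xi-\ka)$, with $\xi=a+N$ and $-\ka/2<\xi<0$.

If the two multiplicities of $F_4$ have opposite signs, only $\mathsf f_1$ and $\mathsf f_3$ can occur. If those of $G_2$ have opposite signs, only the constant function can occur. It does so when $2s+l<0$ and $3s+2l<0$, and then
\[
\int_{\fa_+}\delta(k;x)\,dx=\frac{E_3(-s)\,\G(-2s-l)\,\G(-3s-2l)}{E_2(l)E_2(s)E_3(l+s)} .
\]
\end{example}

\end{document}
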